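# The coalescent diagram in every weight, and a Torelli theorem for Garnier systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ohyama and Okumura showed that four regular singular points coalesce to ten singularity types, which give only eight Painlevé equations. We treat any number $N$ of points and prove that such coincidences occur only for $N=4$. For $N\ge5$, Garnier systems of different types are never algebraically equivalent, whatever their parameters. We also prove a precise form of the Sakai–Tsuda conjecture that Okamoto's transformation has no analogue for Garnier systems.

## 1. Introduction

A *type* is a multiset $\lambda=(r_1)\cdots(r_s)$ with $r_i\in\{1,\frac32,2,\frac52,\dots\}$. Put $m_i=\lceil r_i\rceil$. The *weight* is $N=\sum m_i$, and we put $n=N-3$. The type describes an equation $u''=Qu$ on $\mathbb P^1$ with singular points of Poincaré ranks $r_i-1$. Each integral $r_i$ carries a formal exponent $\theta_i\in\mathbb C$.

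The isomonodromic deformations of this equation form the Garnier system $G(\lambda,\theta)$, of order $2n$, recalled in §2. For $N=4$ it is a Painlevé equation.

The *coalescent diagram of weight $N$* starts from $(1)^N$ and has the two kinds of arrows used in [OO]:

- $(r_1)(r_2)\to(r_1+r_2)$, where at most one of $r_1,r_2$ is non-integral;
- $(m)\to(m-\frac12)$, for an integer $m\ge2$.

Algebraically, $G(\lambda,\theta)$ consists of the field $k$ of rational functions of the times, a field $K=k(q_1,\dots,q_n,\nu_1,\dots,\nu_n)$, and a $k$-linear lift $\tau\mapsto\tau^\sharp$ of derivations from $k$ to $K$. We mark the data of a second system with a star.

**Definition.** Two systems are *algebraically equivalent* if $K$ and $K^*$ have a common finite extension $K_1$ over $\mathbb C$ such that $k$ and $k^*$ have the same algebraic closure $k_1$ in $K_1$, and the two lifts $\operatorname{Der}k_1\to\operatorname{Der}K_1$ agree.

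This allows any finite-to-finite algebraic change of the unknowns, together with an algebraic change of the times. The change need not be birational or canonical. It preserves $n$, and hence the weight.

### Previous results

For $N=4$, Ohyama and Okumura [OO, Theorem 1] found ten types and two coincidences, $(2)^2\sim(1)^2(\frac32)$ and $(4)\sim(1)(\frac52)$; see also [PS]. Nagloo and Freitag–Nagloo [Ng, FN] proved inequivalence results for generic parameters. Eagles and Nagloo [EN] classified the transformations within the second Painlevé family.

For $N=5$ the diagram is due to Kimura, Kawamuko and Kawakami [Ki, Km, Kw]. Nakamura and Nakamura–Rains [Nk, NR] studied how to distinguish the *autonomous limits* of these systems by their spectral curves.

For general $N$, constructions and unfoldings of the systems are known [DL, MOA, In]. Sakai and Tsuda conjectured that Okamoto's transformation $w_2$ of Painlevé VI has no analogue for $N\ge5$. Mazzocco [Ma] records the conjecture and gives evidence for it.

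I know of no earlier proof, for any $N\ge5$, that the non-autonomous systems in the diagram are pairwise inequivalent.

### The result

**Theorem.** Let $N\ge4$.

**(a)** The diagram of weight $N$ has $c_N$ types, where
$$\sum_N c_Nx^N=\frac1{1-x}\prod_{m\ge2}\frac1{(1-x^m)^2}.$$
Thus $c_4,c_5,\ldots=10,16,29,45,75,\dots$. All its systems are restrictions of one system of $N$ regular vector fields on a smooth variety, and every arrow is a specialization within that system.

**(b)** Let $N\ge5$, and let $\theta,\theta^*$ be arbitrary. If $G(\lambda,\theta)$ and $G(\lambda^*,\theta^*)$ are algebraically equivalent, then $\lambda=\lambda^*$. Hence the diagram gives exactly $c_N$ inequivalent families.

**(c)** In (b), suppose that the $\theta_i$ are algebraically independent over $\mathbb Q$, and that $\theta^*=M\theta+b$ with $M,b$ rational. Then $M$ is a nonzero multiple of a signed permutation matrix.

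Part (a) is elementary. The main new results are (b) and (c), and both fail for $N=4$. The linear part of $w_2$ is, up to signs, $\theta_i\mapsto\theta_i-\frac12\sum_j\theta_j$. So (c) proves the Sakai–Tsuda conjecture in the following sense: for $N\ge5$, no algebraic transformation acts by a rational affine map that mixes the exponents. I do not classify all equivalent pairs $\theta,\theta^*$ within one type.

### Method and quoted results

Modulo $p$, the nonlinear system determines the Hasse–Witt matrix of a family of hyperelliptic curves (§3). This matrix determines the type (§§4–5).

The link between the $p$-curvature of isomonodromy and the Hitchin map appears in Lam–Litt [LL]. First integrals of Painlevé equations modulo $p$ appear in [JLR]. Returning to characteristic zero by an ultraproduct follows work of Tsuchimoto and of Belov-Kanel–Kontsevich on Weyl algebras. That Hasse–Witt entries solve Picard–Fuchs equations goes back to Igusa and Manin.

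Besides standard algebraic geometry, we use three results.

**(S)** [Se] A finitely generated differential field over $\mathbb Q$, with $n$ commuting derivations, embeds in the field of meromorphic functions on a domain of $\mathbb C^n$.

**(D)** [De, Lemme 5.11] In characteristic zero, an irreducible Lie subalgebra of $\mathfrak{sp}(H)$ generated by maps $x\mapsto\langle x,v\rangle v$ equals $\mathfrak{sp}(H)$.

**(AS)** (Ax–Schanuel, a case of [BCFN, Theorem A].) Let $Y$ be a smooth irreducible complex variety carrying a regular singular flat bundle whose algebraic monodromy group $\mathbb G$ is connected and semisimple. Take an irreducible analytic germ of dimension $n$ that is Zariski dense in $Y$. Then its horizontal lift to the associated $\mathbb G$-torsor has Zariski closure of codimension at most $\dim Y-n$.

## 2. One system for the whole diagram

Let $\mathcal M_N$ be the space of tuples $(D,R,q,\nu)$ such that:

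- $D(x)$ is monic of degree $N$, and $\deg R<N$;
- $R$ vanishes to order at most one at each multiple root of $D$;
- $q_1,\dots,q_n$ are distinct and are not roots of $D$.

It is open in an affine space. Put
$$Q=\frac R{D^2}+\frac VD+\sum_j\Big(\frac3{4(x-q_j)^2}-\frac{\nu_j}{x-q_j}\Big),\qquad \deg V<N.$$
The condition $Q=O(x^{-4})$ at infinity fixes the top three coefficients of $V$. Interpolation fixes the other $n$ if we require each $q=q_j$ to be an apparent singularity:
$$Q=\tfrac34z^{-2}-\nu z^{-1}+\nu^2+Q_1z+\cdots,\qquad z=x-q.\tag{1}$$

Put $LA=2QA'+Q'A-\frac12A'''$. For a derivation $v$ of the coefficients, the equation
$$vQ=LA\tag2$$
is the compatibility condition of $u''=Qu$ and $vu=Au'-\frac12A'u$. This is the $SL$ form of isomonodromy [OO, §5].

At $q$ we have
$$vQ=\tfrac32(vq)z^{-3}-\nu(vq)z^{-2}-(v\nu)z^{-1}+2\nu\,v\nu-Q_1\,vq+O(z).$$
Let $A=\sum_{l\ge-1}\alpha_lz^l$. Expanding $LA$ shows that $vQ-LA=O(z)$ exactly when
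$$vq=2\nu\alpha_{-1}-\alpha_0,\qquad v\nu=Q_1\alpha_{-1}+\nu\alpha_1-\tfrac32\alpha_2.\tag3$$
In that case every derivation $w$ satisfies
$$\operatorname{Res}_{q}A\cdot wQ\,dx=vq\cdot w\nu-v\nu\cdot wq.\tag4$$

For a polynomial $\xi$, let $A_\xi$ be the unique function $a(x)/\prod(x-q_j)$ with $\deg a<N$ and $A_\xi\equiv\xi\pmod D$. Define a vector field $\delta=\delta_\xi$ by (3) with $A=A_\xi$, and by
$$\delta D\equiv\xi D',\qquad \delta R\equiv\xi R'+2\xi'R+2R\,\frac{\delta D-\xi D'}D\pmod D.\tag5$$
These fields are regular on all of $\mathcal M_N$.

They satisfy (2). Indeed, with $F=D^2Q$,
$$D^2(\delta Q-LA)=\delta F-2F\frac{\delta D-AD'}D-2A'F-AF'+\tfrac12D^2A'''.$$
This vanishes modulo $D$ by (5), since $F\equiv R$ and $A\equiv\xi$. Also $\delta Q-LA$ is $O(x^{-4})$ and vanishes at every $q_j$. So $D(\delta Q-LA)$ is a polynomial of degree less than $n$ with $n$ zeros, and is zero.

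A root $a$ of $D$ of multiplicity $m$ has $r=m-\frac12$ if $m\ge2$ and $R(a)=0$. Otherwise it has $r=m$. With $z=x-a$, and modulo $O(z^{-m})$,
$$Q\equiv\begin{cases}(\theta^2-\frac14)z^{-2},&r=1,\\ (t_mz^{-m}+\dots+t_2z^{-2}+\theta z^{-1})^2,&r=m\ge2,\\ t_mz^{1-2m}+\dots+t_2z^{-m-1},&r=m-\frac12,\end{cases}\tag6$$
where $t_m\ne0$. Fix $\lambda$ and $\theta$. The *times* are the $N$ quantities $a,t_2,\dots,t_m$ attached to all the roots, and they generate $k$.

**Lemma 1.** The fields $\delta_\xi$ preserve $\lambda$ and $\theta$. The map $\xi\mapsto\delta_\xi|_k$ is an isomorphism $k[x]/(D)\to\operatorname{Der}k$. This also holds in characteristic $p>2N$.

*Proof.* The first equation in (5) is realized by $\delta a=-\xi(a)$. In the moving coordinate $z$, the variation of $Q$ is then $LA_0$, where $A_0=A_\xi-\xi(a)=O(z)$. This does not increase the pole order. Cancellation of the leading term gives
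$$L(O(z^m))=O(z^{-m}).\tag7$$
In particular $\theta$ is preserved when $m=1$. When $r=m\ge2$, the variation of $\sqrt Q$ is $(A_0\sqrt Q)'+O(1)$, so its residue $\theta$ is preserved.

For $1\le l<m$, the leading term of $Lz^l$ is a nonzero multiple of $(l-r)z^{l-1-2r}$, which is not $O(z^{-m})$. So the map is injective. Both sides have dimension $N$. ∎

The system $G(\lambda,\theta)$ is the lift $\delta_\xi|_k\mapsto\delta_\xi$.

The $\xi$ of degree at most two generate Möbius transformations. Normalizing three times gives the usual system in $n$ times. Up to a finite cover, ours is the product of that system with a trivial one. An equivalence of normalized systems therefore gives an equivalence in our sense.

**Proof of (a).** Every type of weight $N$ is reached by first merging points and then lowering ranks. There is one possible part of weight $1$ and there are two of each weight $m\ge2$, which gives $c_N$. The unified system is $\delta_1,\delta_x,\dots,\delta_{x^{N-1}}$.

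For an arrow $\lambda\to\mu$, every point of type $\mu$ is a limit of points of type $\lambda$. For a confluence, split the root of $D$ and keep $R$ fixed, leaving the ramified point, if there is one, in place. For a lowering, perturb $R$ so that it no longer vanishes at the root, keeping it fixed modulo the other factors of $D$. The vector fields and the functions $Q,A_\xi$ depend regularly on the point, so they specialize. ∎

From now on $n\ge2$.

## 3. The $p$-curvature of a Garnier system

We work over a field of characteristic $p>2N$ containing the $\theta_i$. We allow $k$ to be replaced by a finite separable extension, with $K=k(q,\nu)$. A derivation is *vertical* if it kills $k$. The *$p$-curvatures* of the system are the vertical derivations
$$\psi(\tau)=(\tau^\sharp)^p-(\tau^p)^\sharp,\qquad\tau\in\operatorname{Der}k.$$

Put $X=x^p$, $\Delta(X)=D(x)^p$ and $e=(p-1)/2$. Let $U$ be the space of polynomials in $X$ of degree less than $n$. Define the linear operator
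$$\mathcal C\Big(\sum c_lX^l\Big)=\sum_{i\ge0}c_{ip+p-1}X^i.$$
It is the Cartier operator in coordinates. Its kernel consists of the derivatives of polynomials.

### Operators and lattices

Let $\mathcal E=K(x)u\oplus K(x)u'$, with $\partial u=u'$ and $\partial u'=Qu$.

A pair $(v,A)$ satisfying (2), with $A\in K(x)$, is the same as an operator $\hat v$ on $\mathcal E$ that obeys the Leibniz rule for $v$, commutes with $\partial$, and kills $u\wedge u'$. The correspondence is $\hat vu=Au'-\frac12A'u$. These properties pass to $\hat v^p$, which gives a pair $(v^p,A^{[p]})$.

The linear operator $\Psi=\partial^p$ corresponds to a pair $(0,S)$. Its square is the scalar
$$\varphi=S^2Q+\tfrac14S'^2-\tfrac12SS''.\tag8$$
Since $\Psi$ commutes with $\partial$ and with each $\hat v$, we have $\varphi\in K(X)$ and $v\varphi=0$.

Write $\mathcal O$ for the local ring at the point under discussion. At a root $a$ of $D$, the lattice
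$$\Lambda_a=\mathcal Ou\oplus\mathcal Oz^mu'$$
is stable under $z^m\partial$.

At $q=q_j$, put $u_0=z^{1/2}u$ and $u_1=(\partial u_0-\nu u_0)/z$. By (1),
$$\partial u_0=\nu u_0+zu_1,\qquad\partial u_1\in-\nu u_1+\mathcal Ou_0.$$
So $\Lambda_q=\mathcal Ou_0\oplus\mathcal Ou_1$ is $\partial$-stable, and it is generated by $u_0$ and $\partial^2u_0$.

Call $(v,A)$ *admissible* if $A=O(x^2)$ at infinity and, away from the roots of $D$, the function $A$ has at most simple poles at the $q_j$ and no other finite poles.

If $(v,A)$ is admissible, so is $(v^p,A^{[p]})$. This is clear at ordinary points, and at infinity after the change $x\mapsto1/x$, $u\mapsto u/x$. At $q$ we have
$$\hat vu_0=zA\,u_1+\Big(\nu A-\frac A{2z}-\frac{A'}2-\frac{vq}{2z}\Big)u_0,$$
which lies in $\Lambda_q$ by (3). Hence $\hat v$ and $\hat v^p$ preserve $\Lambda_q$, and $zA^{[p]}$ is regular.

### The spectral curve

**Lemma 2.** We have $\varphi=P/\Delta^2$, where
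$$P=P_0+\Delta h,\qquad P_0\in k[X],\quad\deg P_0<N,\quad h=\sum_{j<n}h_jX^j.$$
The $h_j\in K$ are algebraically independent over $k$, and $P$ is squarefree of degree $2n+2$. If $m_i\ge2$, then $P(a_i^p)=0$ exactly when $r_i\notin\mathbb Z$. If $r_i\in\mathbb Z$, the residues of $\sqrt\varphi\,dX$ over $a_i^p$ are $\pm(\theta_i^p-\theta_i)$.

*Proof.* The lattices $\Lambda_q$ show that $\varphi$ is regular at the $q_j$. The identity $\partial_x^p=-x^{-2p}\partial_{1/x}^p$ gives $\varphi=O(X^{-4})$ at infinity. At a root $a$ of $D$, put $Z=z^p$.

If $r=1$, then $z\partial$ has eigenvalues $\frac12\pm\theta$ on $\Lambda_a/z\Lambda_a$. From $Z\Psi=(z\partial)^p-z\partial$ we get
$$\varphi=(\theta^p-\theta)^2Z^{-2}+O(Z^{-1}).$$

If $r>1$, the equation $w'+w^2=Q$ has a formal solution $w=\sqrt Q+r/(2z)+\cdots$ in powers of $z^{1/2}$. The recursion divides only by twice the leading coefficient. Jacobson's formula gives $\varphi=(w^p+\partial_x^{p-1}w)^2$. For $r=m$ this yields
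$$\sqrt\varphi=t_m^pZ^{-m}+\dots+t_2^pZ^{-2}+(\theta^p-\theta)Z^{-1}+O(1).$$
For $r=m-\frac12$ it yields $\varphi-Q^p=O(z^{-pr-r-p+1})$. This difference is a series in $Z$, and $r-1<p/2$, so it is $O(Z^{-m})$.

This proves the form of $P$ and the local assertions. It also shows that $P$ vanishes to order at most one at the multiple roots of $\Delta$.

As a polynomial in $\nu$, the function $Q$ has degree two. Its top part is $H(x)/D(x)$, where $\deg H<n$ and $H(q_j)=\nu_j^2D(q_j)$. The top parts of $S$ and $\varphi$ are therefore $(H/D)^e$ and $(H/D)^p$. So the top parts of the $h_j$ are the $p$-th powers of the coefficients of $H$. These are algebraically independent, and hence so are the $h_j$.

Thus $P$ is the generic member of its family. It has no double zero at a simple root $a^p$ of $\Delta$, because $P'(a^p)$ involves $h(a^p)$. Away from $\Delta$, a double zero imposes two independent conditions on $h$, while its position gives only one parameter. So $P$ is squarefree. ∎

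**Proposition 3.** The $k$-span of the $p$-curvatures has a basis $\psi_0,\dots,\psi_{n-1}$ with these properties.

1. The $\psi_i$ commute and are linearly independent over $K$.
2. Their annihilator in $\Omega_{K/k}$ has basis $dh_0,\dots,dh_{n-1}$.
3. $\psi_i^p=\sum_j\mathsf a_{ij}\psi_j$, where $\mathsf a$ is the matrix of the map $U\to U$, $f\mapsto\mathcal C(fP^e)$, in the monomial basis.

The matrix $\mathsf a$ is the Hasse–Witt matrix of $y^2=P$.

*Proof.* Say that a vertical admissible pair $(v,A)$ has *class* $f\in K[X,1/\Delta]$ if $A-fS=O(z^m)$ at every root of $D$. Put
$$\ell_j(f)=\sum_i\operatorname{Res}_{X=a_i^p}\frac{fX^j\,dX}\Delta,\qquad0\le j<n.$$

*Step 1: a pair of class $f$ satisfies*
$$\iota_v\sum_j dq_j\wedge d\nu_j=\sum_j\ell_j(f)\,dh_j.\tag9$$
Let $w$ be vertical, acting on $\mathcal E$ coefficientwise. Then $[w,\Psi]=(\operatorname{ad}\partial)^{p-1}[w,\partial]$. Multiplying by $\Psi$ and taking traces gives
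$$w\varphi=\partial_x^{p-1}(S\cdot wQ).$$
Apply the residue theorem to $A\cdot wQ\,dx$. At the roots of $D$ we have $wQ=O(z^{-m})$. So by (4) the left side of (9), evaluated on $w$, equals
$$-\sum_i\operatorname{Res}_{x=a_i}fS\cdot wQ\,dx=\sum_i\operatorname{Res}_{X=a_i^p}f\cdot w\varphi\,dX=\sum_j\ell_j(f)\,wh_j.$$

*Step 2: if $\tau=\delta_\xi|_k$, then $\psi(\tau)$ has class $\xi^p$.*

The operator $T=\hat\delta_\xi-\xi\partial$ preserves each $\Lambda_a$. Indeed $Tu\in\Lambda_a$, and
$$[T,z^m\partial]=\big(mz^{m-1}(\xi(a)-\xi)+z^m\xi'\big)\partial\in\mathcal Oz^m\partial.$$
The formulas of Jacobson and Hochschild for $p$-th powers give
$$T^p=\hat\delta_\xi^p-\xi^p\Psi-\zeta\partial$$
with $\zeta\in k[x]$, since all the commutators involved lie in $k[x]\partial$. As $T^pu\in\Lambda_a$, the admissible pair
$$(v,A)=(\delta_\xi^p-\delta_\zeta,\ A_\xi^{[p]}-A_\zeta)$$
satisfies $A-\xi^pS=O(z^m)$.

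By (7), $vQ=L(A-\xi^pS)=O(z^{-m})$. The function $Q$ has a pole of order at least $m$ at $a$; for $m=1$ this holds because $H/D$ has a pole there. Hence $va=0$, and then (6) shows that $v$ kills all the times. So $v$ is vertical, and $v=\psi(\tau)$.

Now $\ell_j(\xi^p)=(\sum_i\operatorname{Res}_{a_i}\xi x^jdx/D)^p$. The residue pairing on $k[x]/(D)$ is perfect. So we can choose $\xi_i$ such that $(\ell_j(\xi_i^p))$ is the identity matrix. Let $(\psi_i,A_i)$ be the resulting pairs of class $\xi_i^p$.

By (9), the $\psi_i$ span the $p$-curvatures over $k$, and $\psi_i$ is the Hamiltonian field of $h_i$. From $\psi_i\varphi=0$ we get $\psi_ih_j=0$. Hence the $\psi_i$ commute.

*Step 3: independence.*

Suppose $\sum c_i\psi_i=0$ with $c_i\in K$. Put $A=\sum c_iA_i$ and $f=\sum c_i\xi_i^p$. The operator of the pair $(0,A)$ is traceless and commutes with $\Psi$ and $\partial$. So $A=gS$ with $g\in K(X)$.

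Substitute $A$ for $S$ in (8). We find that $g^2\varphi$ has poles of order at most $4$ at the $q_j$ and at infinity, and no others outside $D$. Being a function of $x^p$, it has no poles at those points. Substituting $A-fS$ shows that $(g-f)^2\varphi$ is regular at the roots of $D$.

Since $P$ is squarefree, $g$ has no finite poles outside $\Delta$, it is $O(X^2)$ at infinity, and $(g-f)/\Delta$ is regular at the roots of $\Delta$. The residue theorem for $gX^jdX/\Delta$ gives $c_j=\ell_j(f)=0$. This proves 1, and 2 follows from (9).

*Step 4: $p$-th powers.*

Put $f=\xi_i^p$. The operator $\hat\psi_i-f\Psi$ sends $u$ into $\Lambda_a$ and commutes with $z^m\partial$, so it preserves $\Lambda_a$. Its two terms commute, so its $p$-th power is $\hat\psi_i^p-f^p\varphi^e\Psi$. Thus $\psi_i^p$ has class $f^p\varphi^e$.

For a Laurent series $g$ at a finite point, $\operatorname{Res}g^pX^ldX$ vanishes unless $l\equiv-1\pmod p$, and $\operatorname{Res}g^pX^{p-1}dX=(\operatorname{Res}g\,dX)^p$. Hence
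$$\ell_j(f^p\varphi^e)=\sum\operatorname{Res}\,(f/\Delta)^pX^jP^e\,dX=\sum_l\ell_l(f)^p\,\mathsf a_{lj}=\mathsf a_{ij}.$$
Now 3 follows from (9). ∎

### Reducing an equivalence modulo $p$

Suppose two complex systems are algebraically equivalent. Choose smooth models of the fields on which the finite extensions are étale maps. Spread them out over a finitely generated subring of $\mathbb C$ containing the exponents, so that the fibres are geometrically irreducible.

For each large $p$, specialize to a geometric generic point of the fibre of this ring over $p$. We obtain an equivalence in characteristic $p$ with separable field extensions, for which we keep the notation $k_1\subset K_1$. By generic flatness, algebraically independent $\theta_i$ remain algebraically independent over $\mathbb F_p$.

The two systems have the same $p$-curvatures. So $\psi_i^*=\sum_jB_{ij}\psi_j$ with $B\in GL_n(k_1)$. Taking $p$-th powers gives $\mathsf a^*B=B^{(p)}\mathsf a$, where $B^{(p)}=(B_{ij}^p)$. Equivalently,
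$$\mathcal C\big((Bf)\,P^{*e}\big)=B^{(p)}\,\mathcal C(fP^e)\qquad(f\in U).\tag{10}$$

Put $C_p=k_1K_1^p$. By Proposition 3, the $dh_j$ and the $dh_j^*$ are bases of the same space. So $h$ and $h^*$ are two $p$-bases of one field
$$E_p=C_p(h)=C_p(h^*)$$
over $C_p$. In particular, $E_p$ has commuting $C_p$-derivations $\partial/\partial h_j$, and $J=\partial h^*/\partial h$ is invertible.

## 4. The change of first integrals is affine

**Proposition 4.** For infinitely many $p$, we have $h^*=cBh+g$ with $c\in C_p^\times$ and $g\in C_p^n$.

We first prove two lemmas over $\mathbb C$. Let $\deg\Delta=n+3$ and $\deg P_0\le2n+2$. Regard $P=P_0+\Delta h$, for $h\in U=\mathbb C^n$, as a binary form of degree $2n+2$. Assume it is squarefree for general $h$. Let $\mathcal H$ be the flat bundle of first cohomology groups of the smooth projective curves $y^2=P$.

**Lemma 5.** The monodromy of $\mathcal H$ is Zariski dense in $Sp_{2n}$.

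*Proof.* We first show that the general curve over each component of the discriminant has exactly one node.

A double zero at a root $a$ of $\Delta$ can occur only if $a$ is simple and $P_0(a)=0$. It then occurs on a hyperplane $h(a)=\text{const}$. At a general point of that hyperplane the zero is exactly double, because $h'(a)$ is free.

The pairs $(X_0,h)$ for which $F=P_0/\Delta+h$ has a multiple zero at $X_0$, with $\Delta(X_0)\neq0$, form a smooth irreducible variety of dimension $n-1$. Its tangent vectors satisfy
$$\dot h(X_0)=0,\qquad\dot h'(X_0)+F''(X_0)\dot X_0=0.$$
Suppose its image in $U$ is a hypersurface. Over a general point of the image the projection is immersive. So $F''(X_0)\ne0$, and the tangent hyperplane is $\dot h(X_0)=0$. As $n\ge2$, this hyperplane determines $X_0$. It also distinguishes the hypersurface from the hyperplanes above. This proves the claim about nodes.

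The monodromy is generated by meridians, and each acts by a positive power of a Picard–Lefschetz transvection. The total space $y^2=P_0+\Delta h$ is rational, since one can solve for $h_0$. By the global invariant cycle theorem, $\mathcal H$ has no invariants. So the vanishing cycles span the fibre.

Form a graph whose vertices are the roots of $P$ that are not multiple roots of $\Delta$. There are at least $2n+2-(n+3)/2>3$ vertices. Each vanishing cycle gives an edge joining the two roots that collide.

Monodromy is transitive on the roots that move with $h$, because their incidence variety is irreducible. Hence these roots are connected in the graph. Each remaining vertex collides with a moving root. So the graph is connected.

Two vanishing cycles whose edges share exactly one vertex have odd intersection number. Thus any two vanishing cycles are joined by a chain with nonzero consecutive intersections. A nonzero subspace stable under the logarithms of the transvections contains one vanishing cycle, and therefore all of them. Now apply (D). ∎

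**Lemma 6.** For general $h$, the map $w\mapsto[\Delta w\,dX/y^3]\in\mathcal H_h$ is injective on polynomials of degree at most $2n-2$.

*Proof.* If the form is exact, it equals $d(\rho/y)$ with $\deg\rho\le n+1$. Thus $\Delta w=\rho'P-\frac12\rho P'$. Let $a$ be a root of $\Delta$ of multiplicity $m$, and put $z=X-a$.

If $P_0(a)=0$, then $P$ has a simple zero at $a$. Comparing orders gives $\rho=O(z^m)$.

If $P_0(a)\ne0$, then $\rho/y=c_a+O(z^{m+1})$ for a constant $c_a$. So
$$\rho=c_a\Big(\sqrt{P_0}+\frac{h(a)\Delta}{2\sqrt{P_0(a)}}\Big)+O(z^{m+1}).$$

It follows that $\rho$ modulo $\Delta$, and hence $\rho$ itself, is a linear function of $c=(c_a)$ that does not depend on $h$. Comparing the coefficients of $z^m$ gives $(M_0-\operatorname{diag}h(a))c=0$ for a matrix $M_0$ independent of $h$. The determinant is a polynomial in $h$ with top part $\pm\prod_ah(a)\ne0$. For general $h$ we get $c=0$, so $\rho=0$ and $w=0$. ∎

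**Proof of Proposition 4.**

*Passage to characteristic zero.* Let $E$ be a nonprincipal ultraproduct of the differential fields $E_p$. For the curve $y^2=P$ over $E$ and $0\le i<n$, define
$$\gamma_i(\rho\,dX/y^{2l+1})=\text{the coefficient of }X^i\text{ in }\mathcal C(\rho P^{e-l}),$$
computed in each factor. Since $e\equiv-\frac12\pmod p$, these functionals kill exact forms and commute with the $\partial/\partial h_j$. They are therefore horizontal functionals on $H^1_{\rm dR}$.

They are linearly independent. Indeed, in characteristic zero or $p>2N$, the space $H^1_{\rm dR}$ is represented by the residue-free forms $\rho\,dX/y$ with $\deg\rho\le2n$. In each factor, the $\gamma_i$ are the coordinates of the Cartier map from $H^1_{\rm dR}$ to the regular differentials of the Frobenius twist. This map is surjective for a smooth projective curve.

Define $\gamma_i^*$ in the same way, and change these functionals by the constant matrix $(B^{(p)})^{-1}$. Put $\omega(f)=[f\,dX/y]$. Then (10) becomes
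$$\gamma_i(\omega(f))=\gamma_i^*(\omega^*(Bf))\qquad(f\in U).\tag{11}$$

Apply (S) to the differential field generated by these finitely many data. The coefficients of $P_0,\Delta,P_0^*,\Delta^*$ and $B$ become complex numbers. The $h_j$ become local coordinates, and $h\mapsto h^*$ becomes a biholomorphic germ. The $\gamma_i$ and the $\gamma_i^*$ become independent flat functionals on $\mathcal H$ and on $\mathcal H^*$, satisfying (11).

Let $Y\subset\mathbb C^{2n}$ be the Zariski closure of the graph of the germ. Shrink $Y$ and pass to a finite étale cover, so that the algebraic monodromy group $\mathbb G$ of $\mathcal H\oplus\mathcal H^*$ is connected. Since $Y$ dominates both factors, Lemma 5 shows that $\mathbb G$ surjects onto both copies of $Sp_{2n}$. By Goursat's lemma, either $\mathbb G=Sp_{2n}\times Sp_{2n}$, or $\mathcal H\cong\mathcal H^*$ as flat bundles on $Y$.

We view (11) as equations on the fibres of the $\mathbb G$-torsor. The $Sp_{2n}$-orbit of a pair of independent functionals is open in a quadric $\langle\cdot,\cdot\rangle=\text{const}$ in $\mathbb C^{4n}$, and has dimension $4n-1$.

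*The product case is impossible.* Fix the second factor. The equations with $i=0,1$ confine the pair $(\gamma_0,\gamma_1)$ to an affine space of dimension $2n$. They therefore have codimension at least $2n-1$. But $2n-1>n\ge\dim Y-n$, which contradicts (AS).

*The other case.* Identify $\mathcal H^*$ with $\mathcal H$. We have $\dim Y<2n$, since otherwise $\mathbb G$ would be the product. By (AS), the equations (11) imply no condition of codimension $n$ or more.

Let $\gamma$ be a nonzero constant combination of the $\gamma_i$, and let $\gamma^*$ be the same combination of the $\gamma_i^*$. Suppose they are independent. Then (11) confines $(\gamma,\gamma^*)$ to a linear space of dimension $3n$ in $\mathbb C^{4n}$. The quadratic form is nondegenerate and $3n>2n$, so this space is not contained in the quadric. We obtain a condition of codimension at least $n$, a contradiction.

So $\gamma^*$ is always proportional to $\gamma$. Hence $\gamma_i^*=c_0\gamma_i$ for a single constant $c_0\ne0$. The section $\omega(f)-c_0\omega^*(Bf)$ is then killed by all $n$ functionals $\gamma_i$. If it were nonzero, this would again be a condition of codimension $n$. Therefore
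$$\omega(f)=c_0\,\omega^*(Bf).$$

Put $T=J^{-1}B$, and differentiate in the direction $Tw$, where $w\in U$. We get
$$[\Delta\,f\,(Tw)\,dX/y^3]=c_0\,[\Delta^*(Bf)(Bw)\,dX/y^{*3}].$$
The right side is symmetric in $f$ and $w$. By Lemma 6, $f\cdot Tw=w\cdot Tf$. So $T$ is multiplication by the polynomial $T1$. This polynomial is constant in $X$, since $T$ preserves $U$.

Thus $J$ is a scalar multiple of $B$ in $E$. It follows that $J=cB$ in $E_p$ for infinitely many $p$. From $dh^*=cB\,dh$ we get $dc\wedge dh_j=0$ for all $j$. As $n\ge2$, this gives $dc=0$. So $c$ and the entries of $h^*-cBh$ lie in $C_p$. ∎

## 5. The Hasse–Witt matrix determines the poles

Fix a prime as in Proposition 4, large in terms of $n$. Substitute $h^*=cBh+g$ in (10). Both sides have degree at most $e<p$ in the $p$-basis $h$. So (10) is an identity of polynomials in $h$. From now on we treat $h$ as a variable, over an algebraic closure $\Omega$ of $C_p$.

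**Proposition 7.** One of the following holds.

1. $\Delta$ divides $P$, and $\Delta^*$ divides $P^*$.
2. A substitution in $SL_2(\Omega)$ carries the binary forms $\Delta^*$ and $P^*$ to nonzero constant multiples of $\Delta$ and $P$.

Let $\mathsf V=\Omega\oplus U$. Define algebra homomorphisms $\pi,\pi^*:\operatorname{Sym}\mathsf V\to\Omega[X]$ by
$$\pi(s,h)=sP_0+\Delta h,\qquad\pi^*(s,h)=sP_0^*+\Delta^*(cBh+sg).$$
Since $e<p$, the $e$-th powers span $\operatorname{Sym}^e\mathsf V$. So (10) gives
$$\mathcal C\big(Bf\cdot\pi^*\Phi\big)=B^{(p)}\mathcal C\big(f\cdot\pi\Phi\big)\qquad(f\in U,\ \Phi\in\operatorname{Sym}^e\mathsf V).\tag{12}$$

Let $G=\gcd(P_0,\Delta)$, which is squarefree. Put
$$\Delta_1=\Delta/G,\qquad d_1=\deg\Delta_1,\qquad d=n-1+d_1=2n+2-\deg G.$$
The next two lemmas apply equally to the starred data.

**Lemma 8.** For $m\ge d_1$, the space $\pi(\operatorname{Sym}^m\mathsf V)$ contains $G^m\Delta_1^{d_1}\rho$ for every polynomial $\rho$ of degree at most $md-d_1^2$.

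*Proof.* After division by $\Delta^m$, the space is spanned by the functions $(P_0/\Delta)^jf$ with $0\le j\le m$ and $\deg f\le(m-j)(n-1)$.

We claim that, for $j\le m-d_1$, it contains every function $\rho/\Delta_1^j$ that is $O(X^{m(n-1)})$ at infinity. This is clear for $j=0$. The reduced denominator of $P_0/\Delta$ is $\Delta_1$. So for $j>0$ we can lower $j$ by subtracting $(P_0/\Delta)^jf$ with $\deg f<d_1\le(m-j)(n-1)$. The case $j=m-d_1$ is the lemma. ∎

**Lemma 9.** Let $m=e-2n-2$ and $\deg\rho\le(2n+2)^2$. If $\mathcal C(\rho\cdot\pi(\operatorname{Sym}^m\mathsf V))=0$, then $\rho=0$.

*Proof.* Suppose $\rho\ne0$. Put $\Theta=\rho\,G^m\Delta_1^{d_1}$ and $l_0=md-d_1^2$. By Lemma 8, $\Theta f$ is a derivative whenever $\deg f\le l_0$.

Translate $X$ so that $\Theta(0)\ne0$. Then $l_0<p-1$, and the coefficients of $X^{p-1-l_0},\dots,X^{p-1}$ in $\Theta$ vanish. Write $\Theta=\Theta_-+\Theta_+$, where $\Theta_-\neq0$ has degree less than $p-1-l_0$, and $X^p$ divides $\Theta_+$.

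The polynomial $\Theta$ satisfies $F\Theta'=F_1\Theta$, with $F=\rho\Delta$ and $\deg F_1<\deg F$. For large $p$ we have $l_0>\deg F$. The contributions of $\Theta_-$ and $\Theta_+$ to this equation then involve disjoint powers of $X$. So $\Theta_-$ satisfies it too, and $(\Theta_-/\Theta)'=0$.

The order of $\Theta_-/\Theta$ at each point is thus a multiple of $p$. For large $p$, all roots of $\Theta$ have multiplicity less than $p$. Hence $\Theta$ divides $\Theta_-$. This gives $m\deg G<p-1-l_0$, so
$$m(2n+2)<p+d_1^2.$$
This is false for large $p$, since $m\sim p/2$. ∎

**Proof of Proposition 7.** Evaluating $\pi$ and $\pi^*$ at the points $X$ defines irreducible curves $\Gamma,\Gamma^*\subset\mathbb P(\mathsf V^\vee)$ of degree at most $2n+2$. Such curves are cut out, as sets, by forms of degree $2n+2$.

Let $\Phi$ be such a form with $\pi\Phi=0$. Apply (12) to the multiples of $\Phi$, with $Bf=1$. Lemma 9 for the starred data gives $\pi^*\Phi=0$. Hence $\Gamma^*\subset\Gamma$, and so $\Gamma^*=\Gamma$.

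Restrict the functionals to $U\subset\mathsf V$. We see that the transpose of $B$ preserves the rational normal curve of evaluation functionals in $\mathbb P(U^\vee)$. As $n\ge2$, $B$ is a scalar $b$ times a substitution from $SL_2(\Omega)$.

The Cartier operator is independent of the coordinate. Explicitly, $\mathcal C\sigma=\sigma^{(p)}\mathcal C$ for $\sigma\in SL_2(\Omega)$, as maps from binary forms of degree $(n+1)p-2$ to those of degree $n-1$. After a substitution in the starred data, we may therefore assume $B=b$.

The equality $\Gamma=\Gamma^*$ now says that
$$P^*/\Delta^*=\kappa\,P/\Delta,\qquad\kappa=cb,\tag{13}$$
for all $h$. If $d_1=0$, this gives alternative 1.

Suppose $d_1\ge1$. The polynomials $P/G$ have no common root as $h$ varies. So by (13), $G^*=\Delta^*/\Delta_1$ is a polynomial, and $P^*=\kappa G^*P/G$. Then (10) reads
$$\mathcal C\big(\Theta\,f\,(P/G)^e\big)=0,\qquad\Theta=b\kappa^eG^{*e}-b^pG^e,$$
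for all $f$ and $h$. By Lemma 8,
$$\mathcal C(\Theta\Delta_1^{d_1}X^l)=0\qquad\text{for }0\le l\le ed-d_1^2+n-1.$$

The upper bound is at least $p-1$. For $d\ge3$ this holds because $p$ is large. The only other case is $n=2$, $d_1=1$, where the bound equals $p-1$.

So every coefficient of $\Theta\Delta_1^{d_1}$ vanishes. Hence $G^*$ is a constant multiple of $G$, which gives alternative 2. ∎

## 6. Proof of (b) and (c)

**(b)** By Lemma 2, the type is determined by the multiplicities of the roots of $\Delta$, together with the set of multiple roots at which $P$ vanishes. Alternative 2 of Proposition 7 preserves these data. In alternative 1, both $\Delta$ and $\Delta^*$ divide squarefree forms, so both types are $(1)^N$. In either case $\lambda=\lambda^*$.

**(c)** We may assume there is at least one exponent. Put $\mu_i=\theta_i^p-\theta_i$. These elements are algebraically independent over $\mathbb F_p$, and $\mu^*=M\mu$ for large $p$.

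Alternative 1 would force $\mu=0$, so alternative 2 holds. The quadratic differentials $P\,dX^2/\Delta^2$ and $P^*dX^2/\Delta^{*2}$ then agree up to a Möbius transformation and a constant factor. Comparing residues by Lemma 2 gives
$$(M\mu)_{\sigma(i)}=\pm\rho\,\mu_i$$
for a permutation $\sigma$ and some $\rho\in\Omega^\times$.

If there is one exponent, this shows $M\ne0$. Otherwise we have the polynomial identities
$$(M\mu)_{\sigma(i)}\,\mu_j=\pm(M\mu)_{\sigma(j)}\,\mu_i.$$
They show that the linear form $(M\mu)_{\sigma(i)}$ is a multiple of $\mu_i$, and hence that $\rho\in\mathbb F_p^\times$.

So $M$ is a nonzero multiple of a signed permutation matrix modulo infinitely many primes. There are finitely many signed permutation matrices, so the same holds over $\mathbb Q$. ∎
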